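\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{times}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{obs}{Observation}

\newcommand{\E}{\mathrm{E}}
\newcommand{\st}{\mbox{$s$-$t$} }
\newcommand{\T}{\mathcal{T}}

\title{The Held-Karp Relaxation for the $s$-$t$ Path TSP\\ Has Integrality Gap $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the integrality gap of the Held-Karp relaxation for the metric \st path TSP is exactly $3/2$, as has been conjectured. The best published upper bound was $1.5273$; the known algorithms with approximation ratio $3/2$ or less compare their output with an optimal path and do not bound the gap. Our proof gives a deterministic polynomial-time algorithm that rounds any feasible solution to a Hamiltonian \st path of at most $3/2$ times its cost. The algorithm does not decompose the solution into spanning trees. It repairs all narrow cuts at once by an interval covering linear program, uses the dual of that program to divide the vertices into blocks, and recovers the whole cost of the repair by deleting well-separated edges from a tree built on these blocks.
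\end{abstract}

\section{Introduction}

Christofides' algorithm~\cite{C,Ser} for the metric traveling salesman problem (TSP) returns a tour of cost at most $3/2$ times the optimum of the Held-Karp relaxation~\cite{HK}, as Wolsey~\cite{W} showed in 1980 (see also~\cite{SW}). In the \st path TSP the salesman has to start at $s$ and finish at a different vertex $t$. Here simple examples show that the integrality gap is at least $3/2$, and the central conjecture about the path relaxation has been that these examples are the worst ones; see, for instance, \cite{SvZ,TV:gap}. This paper proves the conjecture.

Hoogeveen~\cite{H} showed that the path version of Christofides' algorithm has ratio $5/3$. An, Kleinberg, and Shmoys~\cite{AKS} obtained the bound $\frac{1+\sqrt5}{2}$ on both the approximation ratio and the integrality gap. They wrote the LP solution as a convex combination of spanning trees, and isolated the obstacle to Wolsey's argument: the \emph{narrow} cuts, of capacity less than two, which form a chain. The bound was lowered to $1.6$ by Seb\H{o}~\cite{S}, to $1.599$ by Vygen~\cite{V}, and to $1.566$ by Gottschalk and Vygen~\cite{GV}. Seb\H{o} and van Zuylen~\cite{SvZ} reached $\frac32+\frac1{34}$ by deleting tree edges before correcting parities. Sharper analyses of their algorithm gave $1.5284$ (Traub and Vygen~\cite{TV:gap}) and $1.5273$ (Zhong~\cite{Zh}); the computations reported in~\cite{TV:gap} indicate that this is the limit of that analysis. The conjectured value was known for unit-weight graphical metrics, by Seb\H{o} and Vygen~\cite{SV} and, with another proof, Gao~\cite{Gao}.

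The approximation ratio has meanwhile been improved by other means. Using dynamic programming, Traub and Vygen~\cite{TV:dp} achieved $\frac32+\epsilon$ and Zenklusen~\cite{Z} achieved $\frac32$. The reduction of Traub, Vygen, and Zenklusen~\cite{TVZ}, applied to the algorithm of Karlin, Klein, and Oveis Gharan~\cite{KKO}, gives slightly less than $\frac32$. These algorithms guess parts of an optimal path, and their guarantees are not relative to the relaxation.

Our main result (Theorem~\ref{t:main}) is that every feasible solution $x$ can be rounded to a path of cost at most $\frac32c(x)$. We correct parities using the vector $\frac12x+\mu$, where $\mu\le x$ makes up for what $\frac12x$ lacks on the narrow cuts. This leaves only $x-\mu$ to pay for connectivity, which is in general too little for a spanning tree. We therefore delete edges of the tree. The parity correction usually reconnects what the deletions separate; it can fail to do so only when one of its edges passes over two of them.

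Three ideas make the savings large enough. First, we choose $\mu$ to minimize its total \emph{mass}, ignoring the costs, so that it favors edges that lie in many narrow cuts. The dual of this covering problem selects a subchain of the narrow cuts, and every edge in two cuts of the subchain is used up by $\mu$. Hence few edges pass over a block of the subchain, and none of them is left in $x-\mu$. Second, we do not restrict deletions to narrow cuts: we delete a bottleneck edge in each of several windows of blocks. The windows come from a $3$-coloring that depends on the costs and keeps the deletions apart at all cost scales simultaneously. Third, we compare the tree with $x-\mu$ separately at every cost threshold. Where cheap edges pass through a block, the cut constraints force $x$ to have a surplus that pays for $\mu$; where they do not, a deletion pays.

The closest earlier work is that of Seb\H{o} and van Zuylen~\cite{SvZ}. The idea of deleting edges and the rule for reconnecting are theirs, and Lemma~\ref{l:delete} is their argument with a convexity observation added. The chain of narrow cuts and the use of a correction vector are from~\cite{AKS}. Selecting cuts by a threshold on their capacity follows~\cite{GV,SvZ}, and building a tree separately between consecutive cuts goes back to~\cite{Gao}.

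Section~\ref{s:pre} collects the tools. Section~\ref{s:main} gives the algorithm and its analysis, and Section~\ref{s:appl} derives a polyhedral form of the result for arbitrary graphs.

\section{Preliminaries}\label{s:pre}

The input is a complete graph $(V,E)$ on $n$ vertices, a metric $c:E\to\mathbb{R}_+$, and distinct $s,t\in V$. We write $\delta(A)$ for the set of edges with exactly one end in $A$. For $x\in\mathbb{R}^E$ we put $x(F)=\sum_{e\in F}x_e$ and $c(x)=\sum_e c(e)x_e$, and $x(A,A')$ is the total value of the edges between disjoint sets $A$ and $A'$. Also $r_+=\max\{r,0\}$.

\begin{defn}
The \emph{path-variant Held-Karp relaxation} minimizes $c(x)$ over all $x\in\mathbb{R}^E_+$ that satisfy
\begin{equation}\label{e:lp}
x(\delta(A))\ \ge\ \begin{cases}1&\text{if }|A\cap\{s,t\}|=1,\\ 2&\text{otherwise,}\end{cases}
\qquad\text{for all }\emptyset\ne A\subsetneq V,
\end{equation}
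with equality when $|A|=1$.
\end{defn}

We never use the equalities. Fix any $x\ge0$ satisfying the inequalities~\eqref{e:lp}. Add two pendant vertices $s',t'$ and the edges $s's$ and $tt'$, each with cost $0$ and $x$-value $1$. Until the end of Section~\ref{s:main}, $E$ and $\delta$ include these two edges, while $V$ remains the original vertex set.

A \emph{shore} is a set $U$ with $s'\in U\subseteq V\cup\{s'\}$; its complement $\bar U$ contains $t'$. We picture $s'$ on the left and $t'$ on the right. The \emph{deficit} of a shore $U$ and the \emph{excess} of a nonempty set $A\subseteq V$ are
\[
a(U):=1-\tfrac12x(\delta(U))\le\tfrac12,\qquad \sigma(A):=\tfrac12x(\delta(A))-1\ge0,
\]
where the inequalities follow from~\eqref{e:lp}. A shore is \emph{narrow} if its deficit is positive.

\begin{obs}
Let $A,A'\subseteq V$ be nonempty and disjoint, and let $U,U'$ be shores. Then
\begin{align}
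\sigma(A\cup A')&=\sigma(A)+\sigma(A')+1-x(A,A'),\label{e:union}\\
a(U)-a(U\cup A)&=\sigma(A)+1-x(A,U) &&\text{if }A\subseteq\bar U,\label{e:add}\\
a(U)-a(U\setminus A)&=\sigma(A)+1-x(A,\bar U) &&\text{if }A\subseteq U,\label{e:remove}\\
x(\delta(U)\cap\delta(U'))&\le1-a(U)-a(U') &&\text{if }U\subsetneq U',\label{e:nested}\\
a(U)+a(U')&\le0 &&\text{if }U\not\subseteq U'\text{ and }U'\not\subseteq U.\label{e:cross}
\end{align}
\end{obs}
\begin{proof}
The three identities follow by counting edges. For~\eqref{e:nested}, use $x(\delta(U))+x(\delta(U'))-2x(\delta(U)\cap\delta(U'))=x(\delta(U'\setminus U))\ge2$. For~\eqref{e:cross}, use $x(\delta(U))+x(\delta(U'))\ge x(\delta(U\setminus U'))+x(\delta(U'\setminus U))\ge4$.
\end{proof}

By~\eqref{e:cross} the narrow shores form a chain, which can be found by polynomially many minimum cut computations~\cite{AKS}. The next lemma supplies the correction vector and the subchain.

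\begin{lemma}\label{l:cover}
One can find in polynomial time a vector $0\le\mu\le x$ and narrow shores $\{s'\}=U_1\subsetneq\dots\subsetneq U_\ell=V\cup\{s'\}$ such that, with $C_j:=\delta(U_j)$ and $a_j:=a(U_j)$:
\begin{enumerate}[(i)]
\item $\mu(\delta(U))\ge a(U)$ for every shore $U$;
\item $\mu(C_j)=a_j$ for every $j$;
\item $\mu_e=x_e$ for every edge $e$ that lies in two or more of the cuts $C_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu$ minimize $\mu(E)$ subject to $0\le\mu\le x$ and $\mu(\delta(U))\ge a(U)$ for all narrow $U$. The vector $x$ is feasible for this program. Its dual maximizes $\sum_Ua(U)\alpha_U-\sum_ex_e\omega_e$ over $\alpha,\omega\ge0$ with $\sum_{U:e\in\delta(U)}\alpha_U\le1+\omega_e$ for all $e$. The narrow cuts containing a given edge are consecutive in the chain. So the constraint matrix is totally unimodular, and we can compute an integral optimal dual solution~\cite{Sch}. Let $U_1,\dots,U_\ell$ be the shores with $\alpha_U\ge1$.

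Complementary slackness gives (ii). It gives (iii) because an edge in two of the cuts has $\omega_e\ge1$. It also shows that $\mu_e=0$ if $e$ lies in no $C_j$. Now $\mu_{s's}\ge\frac12$, and every shore other than $\{s'\}$ whose cut contains $s's$ has capacity at least $3$. Hence $U_1=\{s'\}$, and symmetrically $U_\ell=V\cup\{s'\}$.
\end{proof}

The \emph{blocks} are $B_0=\{s'\}$, $B_\ell=\{t'\}$, and the \emph{inner} blocks $B_j=U_{j+1}\setminus U_j$ for $1\le j<\ell$. Thus $C_j$ lies between $B_{j-1}$ and $B_j$. An edge is \emph{long} if it lies in two or more of the cuts $C_j$, and \emph{short} otherwise. The edges of $C_j\cap C_{j+1}$ are said to \emph{jump} $B_j$; let $\beta(B_j)$ be their total $x$-value. By Lemma~\ref{l:cover} and~\eqref{e:nested},
\begin{equation}\label{e:beta}
\beta(B_j)\le\min\{a_j,\ a_{j+1},\ 1-a_j-a_{j+1}\}\le\tfrac13 .
\end{equation}

Put $y:=\frac12x+\mu$. Every cut has $y$-value at least $1$. A \emph{$T$-join} is an edge set whose odd-degree vertices are exactly those of $T$. By the theorem of Edmonds and Johnson~\cite{EJ}, for any nonnegative costs and any vertex set $T$ of even size, a cheapest $T$-join can be found in polynomial time, and it costs no more than any nonnegative vector with value at least $1$ on all cuts $\delta(A)$ with $|A\cap T|$ odd. In particular it costs no more than $y$.

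\begin{lemma}[cf.~\cite{SvZ}]\label{l:delete}
Let $\T$ be a spanning tree on $V\cup\{s',t'\}$, and let $W_1\subsetneq\dots\subsetneq W_r$ be shores such that $\T\cap\delta(W_i)$ is a single edge $e_i$. Let $0\le b_i\le c(e_i)$, and define
\[
\Gamma(b):=\sum_ib_i-\sum_{g\in E}2y_g\Bigl(\sum_{i:g\in\delta(W_i)}b_i-\max_{i:g\in\delta(W_i)}b_i\Bigr),
\]
where an empty maximum is $0$. Then one can find in polynomial time a Hamiltonian \st path on $V$ of cost at most $c(\T)+c(y)-\Gamma(b)$.
\end{lemma}
\begin{proof}
The function $\Gamma$ is convex. So we can move each $b_i$ in turn to $0$ or to $c(e_i)$ without decreasing $\Gamma$. After discarding the indices moved to $0$, we may assume that $b_i=c(e_i)$ for all $i$.

The forest $F=\T\setminus\{e_1,\dots,e_r\}$ has components $Z_0,\dots,Z_r$, where $W_i=Z_0\cup\dots\cup Z_{i-1}$ and $e_i$ joins $Z_{i-1}$ to $Z_i$. For an edge $g$, let $R_g$ consist of two copies of each $e_i$ with $g\in\delta(W_i)$, except for one most expensive such $e_i$. Let $T$ be the symmetric difference of $\{s',t'\}$ and the set of odd-degree vertices of $F$. Let $J$ be a cheapest $T$-join for the costs $c(g)+c(R_g)$. The multigraph formed by $F$, $J$, and all $R_g$ with $g\in J$ costs at most
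\[
c(F)+\sum_gy_g\bigl(c(g)+c(R_g)\bigr)=c(\T)+c(y)-\Gamma(b),
\]
and its odd-degree vertices are $s'$ and $t'$. Since $F$ avoids $\delta(W_i)$, parity forces $J$ to contain some $g\in\delta(W_i)$, and then $F$, $g$, and $R_g$ connect $Z_{i-1}$ to $Z_i$. So the multigraph is connected. Take an Eulerian path from $s'$ to $t'$, remove $s'$ and $t'$, and shortcut.
\end{proof}

\section{Achieving $3/2$}\label{s:main}

\subsection{Algorithm}\label{ss:alg}

Call the cut $C_j$ \emph{high} if $a_j>\frac13$ and \emph{low} otherwise, and let
\[
m_j:=\min\{4a_j,1\}.
\]
The \emph{weight} of an inner block $B_j$ is the least $\theta$ for which some path of short edges, each of cost at most $\theta$, leads from $B_{j-1}$ to $B_{j+1}$ with all its interior vertices in $B_j$. The algorithm makes three independent random choices, in Steps~1, 3, and~4.

\begin{enumerate}
\item Choose $\tau\in(0,1]$ uniformly, and \emph{select} the cuts $C_j$ with $m_j\ge\tau$. These include $C_1$ and $C_\ell$. The blocks between two consecutive selected cuts form a \emph{cell}. The weight of a cell is the largest weight of its blocks.

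\item Process the cells in order of nonincreasing weight, breaking ties by position. Give each cell the least color in $\{1,2,3\}$ that differs from the colors of the nearest already processed cell on its left and the nearest already processed cell on its right, where these exist.

\item Choose uniformly one of the six nonconstant maps from the colors to $\{\text{open},\text{closed}\}$. Cells and their blocks are open or closed according to their color. A high cut between two closed cells is \emph{split}. A \emph{stretch} is a maximal sequence of consecutive open cells.

\item Toss one fair coin, and define one \emph{window} in each stretch. On heads, the window is the cell of the stretch that was processed first. On tails, extend this cell in both directions within the stretch for as long as only high cuts have to be crossed between consecutive cells.

\item Remove the windows from the sequence $B_0,\dots,B_\ell$, and break what remains at the split cuts. The resulting intervals of blocks are the \emph{regions}. Every window lies between two regions. Let $\T$ be the union of:
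\begin{itemize}
\item for each region, a minimum spanning tree on its short edges;
\item for each split cut, a cheapest short edge in it;
\item for each window, a minimum spanning tree of its \emph{window graph}, which consists of the short edges with an end in the window, with the two neighboring regions contracted to a left and a right \emph{terminal}.
\end{itemize}

\item Create one \emph{mark} $(W,e,b)$ for each split cut and each window. For a split cut $C_j$, let $W=U_j$, let $e$ be the edge chosen in it, and let $b=c(e)$. For a window, let $e$ be a most expensive edge on the tree path between its terminals, let $W$ be the component of $\T-e$ containing $s'$, and let $b$ be the largest weight of a cell in the window. Apply Lemma~\ref{l:delete} to $\T$ and the marks.
\end{enumerate}

All edges within a block or between consecutive blocks are short, and $s\in B_1$, $t\in B_{\ell-1}$. So the trees in Step~5 exist, and $\T$ is a spanning tree consisting of short edges.

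\begin{obs}\label{o:marks}
The shores of the marks form a chain, and the difference of any two of them contains a whole inner block. Every mark $(W,e,b)$ has $b\le c(e)$, and every short edge in $\delta(W)$ costs at least $b$.
\end{obs}
\begin{proof}
Any two windows or split cuts have a region between them, which gives the first claim. The second is clear for a split cut. In a window, the tree path between the terminals uses only short edges and so traverses every block of the window; hence $b\le c(e)$. The short edges of $\delta(W)$ form the fundamental cut of $e$ in the window graph, so none is cheaper than $e$.
\end{proof}

\begin{obs}\label{o:colors}
Adjacent cells have different colors. For any $\theta$, two cells that are consecutive among the cells of weight greater than $\theta$ have different colors, and if they are not adjacent, some cell between them has the third color.
\end{obs}
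\begin{proof}
When the later of the two cells was processed, the other was its nearest processed cell on that side. The first cell processed between them had to avoid both colors.
\end{proof}

Each cell is open with probability $\frac12$. Two cells of different colors are both open with probability $\frac16$, both closed with probability $\frac16$, and in each of the other two states with probability $\frac13$.

The remainder of this section proves the following theorem.

\begin{thm}\label{t:main}
For every $x\ge0$ satisfying~\eqref{e:lp}, the algorithm returns a Hamiltonian \st path of expected cost at most $\frac32c(x)$. A path of cost at most $\frac32c(x)$ can be found deterministically in polynomial time.
\end{thm}

Together with the known lower bound of $3/2$ (see~\cite[Figure~1(b)]{AKS}), this determines the gap.

\begin{cor}
The integrality gap of the path-variant Held-Karp relaxation is exactly $3/2$.
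\end{cor}

\subsection{Reduction to a single cost threshold}

Fix $\theta\ge0$. An edge is \emph{cheap} if it is short and costs at most $\theta$. Let $D$ be the set of all other edges. The two pendant edges are cheap. A mark $(W,e,b)$ is \emph{active} if $b>\theta$; by Observation~\ref{o:marks}, $\delta(W)$ then contains no cheap edge. Define
\begin{equation}\label{e:gain}
\Gamma_\theta:=(\text{number of active marks})-3\sum_{(W,W')}x\bigl(\delta(W)\cap\delta(W')\bigr),
\end{equation}
where the sum is over the pairs $W\subset W'$ of shores that are consecutive among those of the active marks.

\begin{lemma}\label{l:key}
For every $\theta\ge0$, \ $\E|\T\cap D|-\E[\Gamma_\theta]\le x(D)-\mu(D)$.
\end{lemma}

We first deduce the theorem. The lemma is proved in the next three subsections.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Integrate Lemma~\ref{l:key} over $\theta\in[0,\infty)$. As $\T$ has only short edges, $|\T\cap D|$ integrates to $c(\T)$. As $x-\mu$ vanishes on long edges, $x(D)-\mu(D)$ integrates to $c(x)-c(\mu)$. An edge $g$ in the cuts of two marks is long by Observation~\ref{o:marks}, so $2y_g=3x_g$. If $g$ lies in the cuts of $k$ active marks, it appears $(k-1)_+$ times in~\eqref{e:gain}. Therefore $\Gamma_\theta$ integrates to $\Gamma(b)$. By Lemma~\ref{l:delete}, the expected cost of the output is at most
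\[
\E[c(\T)-\Gamma(b)]+c(y)\ \le\ c(x)-c(\mu)+\tfrac12c(x)+c(\mu)\ =\ \tfrac32c(x).
\]
The random choices have at most $12\ell\le12(n+1)$ different outcomes, and we can try them all.
\end{proof}

\subsection{Counting the edges of the tree}

From now on $\theta$ is fixed. The following notions do not depend on the random choices.

A \emph{piece} of a block is a connected component of the cheap edges inside that block. Two pieces in consecutive blocks are \emph{linked} if a cheap edge joins them. A piece of an inner block is a \emph{source} if it has no link to the left, a \emph{sink} if it has no link to the right, and a \emph{through piece} if it is neither. Let $N(B)$ be the number of sources plus the number of sinks in $B$; a piece without links counts twice. An inner block is
\begin{itemize}
\item \emph{critical} if it has no through piece, or equivalently, if its weight exceeds $\theta$;
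\item \emph{full} if the whole block is one through piece;
\item \emph{mixed} otherwise.
\end{itemize}
We regard $B_0$ and $B_\ell$ as full blocks with $\beta=N=0$.

Each cut $C_j$ has two \emph{sides}, one in $B_{j-1}$ and one in $B_j$, indicated by the superscripts $-$ and $+$. We omit the subscript $j$ when only one cut is under discussion. Define:
\begin{itemize}
\item $k^-$, the number of pieces of $B_{j-1}$ that are linked across $C_j$;
\item $\nu^-:=(\text{number of through pieces of }B_{j-1}\text{ minus }1)_+$, so that $\nu^-\le(k^--1)_+$;
\item $M^-:=1$ if a source and a through piece of $B_{j-1}$ are linked to a common piece of $B_j$, and $M^-:=0$ otherwise;
\item $p^-$, the probability that $B_{j-1}$ is the last block of a window.
\end{itemize}
The mirror images of these definitions give $k^+,\nu^+,M^+,p^+$; they refer to $B_j$, with sinks in place of sources and ``first'' in place of ``last''. Let $z$ be the probability that $C_j$ is split. A side is \emph{wide} if its $k$ is at least $2$. The cut is \emph{bare} if it has no cheap edge, that is, if $k^-=k^+=0$; otherwise $k^-,k^+\ge1$. Both blocks next to a bare cut are critical.

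The cuts $C_1$ and $C_\ell$ have $k^-=k^+=1$. For every other cut we have
\begin{equation}\label{e:pi}
\pi:=\max\{p^-,p^+\}+z\quad\text{satisfies}\quad\pi\le2a\le1\quad\text{and}\quad2\pi\le2a+\tfrac12 .
\end{equation}
Indeed, a low cut has $z=0$ and $p^\pm\le m/2=\min\{2a,\frac12\}$. A high cut is always selected and has $z=\frac16$. A window ends at it from the left only if the left cell is open and the right cell is closed, or both are open and the coin shows heads. So $p^\pm\le\frac13+\frac1{12}$ and $\pi\le\frac7{12}$, while $2a>\frac23$.

Define the \emph{loss} of the left side of a cut as
\begin{equation}\label{e:loss}
\Lambda^-:=p^-\nu^-+(p^+-p^-)(k^--k^+)_++z(k^--1)_+-(1-p^--p^+-z)M^-.
\end{equation}
Define $\Lambda^+$ by exchanging the superscripts, and let $\Lambda=\Lambda^-+\Lambda^+$. A side that is not wide has loss $0$.

\begin{lemma}\label{l:count}
$2\,\E|\T\cap D|\le\sum_BN(B)+\sum_j\Lambda_j$.
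\end{lemma}
\begin{proof}
In each graph of Step~5, the number of edges of $D$ in the minimum spanning tree is one less than the number of components formed by the cheap edges. Call a cut $C_j$ \emph{interior} if both its blocks lie in the same region or the same window. This has probability $1-p_j^--p_j^+-z_j$. For each interior cut with $M_j^-=1$, declare one source of $B_{j-1}$ that witnesses this to be \emph{redundant}. It is cheaply connected, within its region or window, to a through piece of its own block.

Consider a region whose first block is $B_j$, with $j\ge1$. By following links to the left, we see that each of its components contains a nonredundant source or one of the $k_j^+$ pieces linked across $C_j$. So the region contributes to $|\T\cap D|$ at most its number of nonredundant sources plus $k_j^+-1$. The region containing $B_0$ contributes at most its number of nonredundant sources.

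Consider a window whose last block is $B_{j-1}$, and first omit the right terminal. Each component then contains a nonredundant source or the left terminal. The sources of $B_{j-1}$ are components by themselves. Hence the right terminal has cheap edges to at least $k_j^--\nu_j^-$ different components: one for each source linked across $C_j$, and one more if $B_{j-1}$ has a through piece. So the window contributes at most its number of nonredundant sources plus $1-k_j^-+\nu_j^-$.

A split cut contributes $1$ if it is bare and $0$ otherwise. Every region but the first follows a window or a split cut. Adding up and taking expectations,
\[
\E|\T\cap D|\le(\text{number of sources})+\sum_j\Bigl[p_j^-(k_j^+-k_j^-+\nu_j^-)+z_j(k_j^+-1)_+-(1-p_j^--p_j^+-z_j)M_j^-\Bigr].
\]
The sum of this inequality and its mirror image is the claim.
\end{proof}

\subsection{Charging the tree to the LP solution}

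We now distribute $x(D)$ among the cuts, and show that it pays for the tree and for $\mu$ except next to critical blocks. For a cut $C$ of the subchain, let $\bar x=x(C\cap D)$, $\bar\mu=\mu(C\cap D)$, and $\xi=x(C\setminus D)$. Then
\begin{equation}\label{e:xi}
\xi+\bar x=2-2a,\qquad\bar\mu\le\min\{a,\bar x\}.
\end{equation}

An inner block $B_j$ contains one side of $C_j$ and one side of $C_{j+1}$. Suppose that $B_j$ is mixed, one of these sides is wide, and the other has $k=1$. Then we call the wide side \emph{exposed}. In this case $B_j$ has a unique through piece $P$. We put $h:=a(U_j\cup P)$ if the exposed side belongs to $C_{j+1}$, and $h:=a(U_{j+1}\setminus P)$ if it belongs to $C_j$. All other wide sides have $h:=0$. Note that $h\le\frac12$.

\begin{defn}
The \emph{value} of a side is
\[
v:=\begin{cases}
0&\text{if }k=0,\\
\bar x&\text{if $k=1$ and its block is full},\\
a&\text{if $k=1$ and its block is mixed},\\
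2\sigma(Q)+1-\xi&\text{if $k=1$, its block is critical, and $Q$ is its linked piece},\\
k-\xi-h=k-2+2a+\bar x-h&\text{if }k\ge2.
\end{cases}
\]
\end{defn}

In two situations a side also sends a \emph{request} across its cut. A request names a subset $Q$ of the sender's block and a piece $P'$ of the block on the opposite side.
\begin{enumerate}[(R1)]
\item Both sides of the cut have $k=1$, the sender's block is critical, and the opposite block is mixed. Then $Q$ and $P'$ are the two linked pieces.
\item Both sides of the cut have $k=2$, and the sender is exposed and has $M=0$. Then $Q$ is the sender's block without its through piece. As $M=0$, the links across the cut form a matching, so the cheap edges from $Q$ across the cut all end in one piece $P'$.
\end{enumerate}
The \emph{amount} of the request is
\[
d:=\bigl(x(Q,P')-1-\sigma(Q)\bigr)_+ .
\]
A side that sends no request has $d=0$. The next lemma says that every block can afford the values of its sides and the requests it receives.

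\begin{lemma}\label{l:block}
Let $B$ be an inner block. Let $v_L,v_R$ be the values of the sides it contains, and let $d_L,d_R$ be the amounts requested from it by its left and right neighbors. Then
\[
\Phi(B):=\sum_{P\text{ piece of }B}x(\delta(P)\cap D)-N(B)\ \ge\ v_L+v_R+d_L+d_R-\begin{cases}2\beta(B)&\text{if $B$ is full},\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
We use the subscripts $L$ and $R$ for all data of these two sides and their cuts, so that $B=U_R\setminus U_L$. Let $\sigma_B$ be the sum of the excesses of the pieces of $B$. If there are $q$ pieces, then $N(B)=2q-k_L-k_R$ and $\sum_Px(\delta(P))=2q+2\sigma_B$. The cheap edges leaving the pieces are exactly the cheap edges of the two cuts. Hence
\begin{equation}\label{e:phi}
\Phi(B)=2\sigma_B+(k_L-\xi_L)+(k_R-\xi_R).
\end{equation}
Let $Q_L$ be the set named in the request from the left if $d_L>0$, and $Q_L=\emptyset$ otherwise; define $Q_R$ likewise. By~\eqref{e:union}, a request from the left to the piece $P$ satisfies $0\le\sigma(P\cup Q_L)=\sigma(P)-d_L$, and similarly on the right. If both requests name the same piece, then $0\le\sigma(P\cup Q_L\cup Q_R)\le\sigma(P)-d_L-d_R$. So \emph{the total amount requested from a piece is at most its excess}.

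If $B$ is full, it receives no request, and $\Phi(B)=x(\delta(B)\cap D)=\bar x_L+\bar x_R-2\beta(B)$.

If $B$ is critical, the pieces linked to the left are distinct from those linked to the right. Beyond its term $k-\xi$ in~\eqref{e:phi}, a side with $k=1$ needs twice the excess of its linked piece and receives no request. A wide side has $h=0$ and needs at most the excess of one of its linked pieces. So $2\sigma_B$ suffices.

If $B$ is mixed and both sides are wide, neither is exposed, and $\sigma_B\ge d_L+d_R$ suffices.

Suppose $B$ is mixed and exactly one side is wide, say the right one. Let $P$ be the through piece. By~\eqref{e:add}, $\sigma(P)+1-\xi_L\ge a_L-a(U_L\cup P)=v_L-h_R$. This uses one copy of $\sigma_B$ in~\eqref{e:phi}, and the other copy pays for the requests.

Finally, suppose $B$ is mixed and $k_L=k_R=1$, with through piece $P\ne B$. By~\eqref{e:add} and~\eqref{e:remove},
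\begin{align*}
\sigma(P)-d_R+1-\xi_L&=\sigma(P\cup Q_R)+1-\xi_L\ \ge\ a_L-a(U_L\cup P\cup Q_R),\\
\sigma(P)-d_L+1-\xi_R&=\sigma(P\cup Q_L)+1-\xi_R\ \ge\ a_R-a\bigl(U_R\setminus(P\cup Q_L)\bigr).
\end{align*}
The two shores on the right meet $B$ in $P$ and in $B\setminus P$, respectively. By~\eqref{e:cross} their deficits sum to at most $0$. Adding the two lines gives $\Phi(B)\ge a_L+a_R+d_L+d_R$.
\end{proof}

Let $d^-$ and $d^+$ be the amounts of the requests \emph{sent} by the two sides of a cut. Wide sides pay for all losses:

\begin{lemma}\label{l:wide}
If exactly one side of a cut is wide, its value is at least $\Lambda+\bar x$. If both sides are wide, then $v^-+v^++d^-+d^+\ge\Lambda+2\bar\mu$.
\end{lemma}
\begin{proof}
Consider a wide side, say the left one, and its \emph{surplus}
\[
\rho^-:=v^--\bar x-\Lambda^-=k^--2+2a-h^--\Lambda^-.
\]
Both $\nu^-$ and $(k^--k^+)_+$ are at most $k^--1$, so~\eqref{e:loss} gives $\Lambda^-\le\pi(k^--1)$. With~\eqref{e:pi} we obtain $\rho^-\ge0$ in each of the following cases.
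\begin{itemize}
\item If $k^-\ge3$, then $\rho^-\ge1+2a-2\pi-h^-\ge\frac12-h^-$.
\item If $k^-=2$ and the side is not exposed, then $\rho^-\ge2a-\pi$.
\item If $k^-=2$, the side is exposed, and $M^-=1$, then $\nu^-=0$ and
\[
\Lambda^-\le(p^+-p^-)_++z-(1-p^--p^+-z)\le2\pi-1\le2a-\tfrac12 .
\]
\end{itemize}
In the remaining case $k^-=2$, the side is exposed, and $M^-=0$. Its two linked pieces are a source and a through piece with no common neighbor in the next block. So $k^+\ge2$, and the first claim of the lemma is proved. Moreover $\Lambda^-=z$. If the cut is high, then $\rho^-\ge\frac23-\frac12-\frac16=0$. Let the cut be low, so that $\Lambda^-=z=0$.

Suppose $k^+=2$. The side sends a request (R2) with a set $Q$, and $h^-=a(U\setminus Q)$, where $U$ is the shore of the cut. Since $x(Q,\bar U)\le x(Q,P')+\bar x$, identity~\eqref{e:remove} gives $h^-\le a+d^-+\bar x$. Thus $v^-+d^-\ge a\ge\Lambda^-+\bar\mu$.

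Suppose $k^+\ge3$. We have $\rho^-\ge-\frac12$, and we claim that $\rho^+\ge\frac12$. If the right side is not exposed, this is the mirror image of the first case above. If it is exposed, then $\nu^+=0$ and $\Lambda^+\le2a(k^+-2)$, so $\rho^+\ge(1-2a)(k^+-2)+2a-\frac12\ge\frac12$.

So when both sides are wide, either $\rho^-+\rho^+\ge0$, or on each side $v+d$ is at least its loss plus $\bar\mu$. As $\bar x\ge\bar\mu$, the second claim follows.
\end{proof}

Define the \emph{shortfall} of the cut $C_j$ as
\[
u_j:=\Lambda_j+2\bar\mu_j-v_j^--v_j^+-d_j^--d_j^+ .
\]
An edge leaves at most two pieces, so $2x(D)\ge\sum_B(\Phi(B)+N(B))$, summed over the inner blocks. A long edge in $k$ cuts jumps $k-1$ blocks and has $\mu_e=x_e$, so $\mu(D)=\sum_j\bar\mu_j-\sum_B\beta(B)$. Lemmas~\ref{l:count} and~\ref{l:block} now give
\begin{equation}\label{e:budget}
x(D)-\mu(D)-\E|\T\cap D|\ \ge\ \sum_{B\text{ critical or mixed}}\beta(B)-\frac12\sum_ju_j .
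\end{equation}

If exactly one block next to $C_j$ is critical, let $S_j$ be the shore obtained from $U_j$ by moving to the other side all pieces of that block that are linked across $C_j$. Put $\varepsilon_j:=\frac12-a(S_j)\ge0$.

\begin{lemma}\label{l:short}
Consider a cut of the subchain and the two blocks next to it.
\begin{enumerate}[(a)]
\item If neither block is critical, then $u\le0$.
\item If both are critical, then $u=2a$ if the cut is bare, and $u\le\frac23m$ otherwise.
\item If exactly one is critical, then $u\le\min\{\frac m2,1-2a\}$. If the other is full, then also $u\le\frac m2-\min\{\frac m2,\varepsilon\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A bare cut has $u=2\bar\mu=2a$. Assume that the cut is not bare. A side with $k=1$ in a full or mixed block has $v\ge\bar\mu$. So by Lemma~\ref{l:wide} we have $u\le0$, which implies all the claims, unless some side with $k=1$ lies in a critical block.

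Let this be the left side, with linked piece $Q$. Let $U$ be the shore of the cut and $S=U\setminus Q$. The value $v^-=2\sigma(Q)+1-\xi$ satisfies
\begin{equation}\label{e:three}
v^-\ge1-\xi=\bar x-(1-2a),\qquad v^-\ge a-a(S),\qquad v^-+\bar x\ge1-2a(S).
\end{equation}
The first inequality uses~\eqref{e:xi} and the second uses~\eqref{e:remove}. For the third, note that $Q$ is a source, so $v^-=x(\delta(Q)\cap D)-1$. Every edge of $\delta(S)$ belongs to $D$ and to $\delta(Q)\cup\delta(U)$, so $v^-+\bar x\ge x(\delta(S))-1$.

\emph{The right side is wide or lies in a full block.} Then $v^+\ge\Lambda+\bar x$, so $u\le2\bar\mu-\bar x-v^-$. Using $\bar\mu\le\min\{a,\bar x\}$, the three inequalities of~\eqref{e:three} give, in turn,
\[
u\le1-2a,\qquad u\le a(S),\qquad u\le2a-(1-2a(S)).
\]
Since $\frac m2=\min\{2a,\frac12\}$, the last two imply $u\le\frac m2-(\frac12-a(S))$. This proves (b) and (c) in this case.

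\emph{The right side has $k=1$ and lies in a mixed block.} Then $\Lambda=0$ and $v^+=a\ge\bar\mu$. The request (R1) has $d^-\ge\xi-1-\sigma(Q)$, so $v^-+d^-\ge(1-\xi)_+$. Hence $u\le\bar\mu-(1-\xi)_+\le\min\{a,1-2a\}$, and $a\le\frac m2$.

\emph{The right side has $k=1$ and lies in a critical block}, with linked piece $Q'$. Then $\Lambda=0$, and $v^-+v^+=2(\sigma(Q)+\sigma(Q')+1-\xi)\ge2(1-\xi)_+$ by~\eqref{e:union}. Hence $u\le2\min\{a,1-2a\}\le\frac23m$.
\end{proof}

\subsection{Proof of $3/2$-approximation}

By~\eqref{e:budget}, the following lemma implies Lemma~\ref{l:key} and so completes the proof of Theorem~\ref{t:main}.

\begin{lemma}\label{l:gain}
$\displaystyle\E[\Gamma_\theta]\ \ge\ \frac12\sum_ju_j-\sum_{B\text{ critical or mixed}}\beta(B)$.
\end{lemma}
\begin{proof}
The active marks are those of the bare split cuts and those of the windows of stretches that contain a critical block. Such a window contains a critical block itself, since it includes a heaviest cell of its stretch. If there is no critical block, then $\Gamma_\theta=0$ and Lemma~\ref{l:short}(a) suffices. So assume there is one.

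Call two critical blocks \emph{successive} if no critical block lies between them. The cuts $C_j$ between two successive critical blocks form a \emph{run}; the two blocks are its \emph{ends}, and the blocks between them are the blocks \emph{of} the run. A bare cut is a run by itself. We call a cut \emph{special} if it is bare and high. By Observation~\ref{o:colors}, the ends of a run have different colors if at least one of its cuts is selected. If at least two are selected and both ends are open, then some block of the run is closed.

\paragraph{The number of active marks.}
Count each stretch at its first critical block. For a run $J$, let $X_J=1$ if its right end is open and not in the same stretch as its left end, or if $J$ is a special cut that is split; otherwise let $X_J=0$. The first critical block is open with probability $\frac12$. So the expected number of active marks is $\frac12+\sum_J\E[X_J]$.

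We divide the pairs $(W,W')$ in~\eqref{e:gain} into two kinds. A pair is of the \emph{first kind} if $W'\setminus W$ contains a closed critical block, and of the \emph{second kind} otherwise.

\paragraph{Pairs of the first kind.}
A \emph{barrier} is a maximal sequence of successive critical blocks that are all closed and have no special cut between them. A barrier cannot extend past an active mark, because the mark belongs to a special cut or to a window with an open critical block. So for each pair of the first kind, $W'\setminus W$ contains a whole barrier. There are critical blocks on both sides of this barrier, and each edge of $\delta(W)\cap\delta(W')$ jumps all its blocks. Different pairs give different barriers.

Consider a critical block other than the first. It begins a barrier only if it is closed and the previous critical block is open, or both are closed and a special cut separates them. This has probability at most $\frac13$, plus $\frac16$ if the cut on its left is special. The mirror statement holds for ending a barrier.

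Let an edge $g$ jump $i_g$ critical blocks and lie in $j_g$ special cuts. If $j_g=0$, count the barriers it jumps by their first blocks. Otherwise fix one special cut containing $g$. No barrier crosses this cut; count those to its left by their first blocks and those to its right by their last blocks. Then the fixed cut contributes no term $\frac16$, and every other special cut containing $g$ contributes at most one. So the expected number of pairs of the first kind with $g\in\delta(W)\cap\delta(W')$ is at most $\frac13i_g+\frac16(j_g-1)_+$.

Now $\sum_gx_gi_g=\sum_{B\text{ critical}}\beta(B)$. Also $\sum_gx_g(j_g-1)_+$ is the sum of $x(C\cap C')$ over consecutive special cuts $C,C'$, which by~\eqref{e:nested} is at most $\sum_{C_j\text{ special}}(1-2a_j)$. Hence the pairs of the first kind reduce $\E[\Gamma_\theta]$ by at most
\[
\sum_{B\text{ critical}}\beta(B)+\sum_{C_j\text{ special}}\bigl(\tfrac12-a_j\bigr).
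\]

\paragraph{Pairs of the second kind.}
An active split cut has closed critical blocks on both sides. So both marks of a pair of the second kind belong to windows. The last critical block of the first stretch and the first critical block of the second stretch are successive, since a critical block between them would be closed or would give another active mark. They are the ends of a run $J$. Both ends are open and at least two cuts of $J$ are selected. Each run arises from at most one pair. Let $Y_J=x(\delta(W)\cap\delta(W'))$ if $J$ arises from $(W,W')$, and $Y_J=0$ if it arises from no pair.

Put $g_J:=\E[X_J-3Y_J]$, reduced by $\frac12-a_j$ if $J$ is a special cut $C_j$. We have shown that
\[
\E[\Gamma_\theta]\ \ge\ \frac12+\sum_Jg_J-\sum_{B\text{ critical}}\beta(B).
\]
Among the cuts outside all runs, only two are next to a critical block, and each of these has $u\le\frac12$. By Lemma~\ref{l:short}, the term $\frac12$ pays for all cuts outside the runs. It remains to prove, for every run $J$, that
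\begin{equation}\label{e:run}
g_J\ \ge\ \frac12\sum_{C_j\in J}u_j-\sum_{B\text{ mixed block of }J}\beta(B).
\end{equation}

\paragraph{Runs with one cut.}
Here $Y_J=0$. If the cut is special, then $g_J=\frac13+\frac16-(\frac12-a)=a=\frac u2$. Otherwise $g_J=\frac m3\ge\frac u2$ by Lemma~\ref{l:short}(b); for a bare low cut this uses $a\le\min\{\frac43a,\frac13\}=\frac m3$.

\paragraph{Longer runs.}
Let $J$ consist of $C_f,\dots,C_l$ with $f<l$. By symmetry assume $m_f\ge m_l$. By Lemma~\ref{l:short}(a), the shortfalls in $J$ sum to at most $u_f+u_l$.

Condition on $\tau$. If no cut of $J$ is selected, then $X_J=Y_J=0$. If exactly one is selected, then $X_J-3Y_J$ has expectation $\frac13$. If two or more are selected, then $X_J=1$ whenever the right end is open, and both ends are open with probability $\frac16$. The expectation is then $\frac12-\frac12\bar Y(\tau)$, where $\bar Y(\tau)$ is the average of $Y_J$ over the coin, given that both ends are open. This is at least $\frac13$, since $Y_J\le\frac13$ by~\eqref{e:beta} and Observation~\ref{o:marks}. Therefore, if $\gamma$ is an upper bound on $\bar Y(\tau)$ for all $\tau\le m_l$, then
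\begin{equation}\label{e:long}
g_J\ \ge\ \frac{m_f-m_l}3+m_l\cdot\frac{1-\gamma}2\ \ge\ \frac{m_f+m_l}4-\frac\gamma2 .
\end{equation}

\emph{Case 1: all blocks of $J$ are full.} The set $S_l\setminus S_f$ is connected by cheap edges. If $J$ arises from $(W,W')$, then a closed block of $J$ lies in $W'\setminus W$. Neither cut contains a cheap edge, so all of $S_l\setminus S_f$ lies in $W'\setminus W$. Hence $W\subseteq S_f\subset S_l\subseteq W'$, and we may take $\gamma=x(\delta(S_f)\cap\delta(S_l))$. We have $\gamma\le\varepsilon_f+\varepsilon_l$ by~\eqref{e:nested}, and $\gamma\le\min\{a_f,a_l\}\le\min\{\frac{m_f}2,\frac{m_l}2\}$ by~\eqref{e:beta}. So Lemma~\ref{l:short}(c) gives
\[
u_f+u_l\le\frac{m_f+m_l}2-\min\Bigl\{\frac{m_f}2,\varepsilon_f\Bigr\}-\min\Bigl\{\frac{m_l}2,\varepsilon_l\Bigr\}\le\frac{m_f+m_l}2-\gamma,
\]
and~\eqref{e:run} follows from~\eqref{e:long}.

\emph{Case 2: $J$ has a mixed block $B$, and $C_f$ and $C_l$ are low.} Let $\tau\le m_l$, so that both cuts are selected, and let $J$ arise from $(W,W')$. In each of the two stretches, the first processed cell contains a critical block, so it does not lie between $C_f$ and $C_l$. A window is never extended across a low cut. Thus $W\subseteq U_f$ and $U_l\subseteq W'$, and we may take $\gamma=\beta(B)$. As $u_f+u_l\le\frac12(m_f+m_l)$, \eqref{e:run} follows from~\eqref{e:long}.

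\emph{Case 3: $J$ has a mixed block $B$, and $C_f$ or $C_l$ is high.} A high cut has $m=1$, so we may assume that $C_f$ is high. On heads the windows are not extended, and the argument of Case~2 gives $Y_J\le\beta(B)$. On tails we use $Y_J\le\frac13$. So we may take $\gamma=\frac12\beta(B)+\frac16$, and the first inequality of~\eqref{e:long} gives
\[
g_J\ \ge\ \frac13+\frac{m_l}{12}-\frac{\beta(B)}4\ \ge\ \frac16+\frac{m_l}4-\beta(B).
\]
By Lemma~\ref{l:short}(c), $u_f\le1-2a_f\le\frac13$ and $u_l\le\frac{m_l}2$. This proves~\eqref{e:run}.
\end{proof}

\section{Application to arbitrary graphs}\label{s:appl}

Theorem~\ref{t:main} needs neither optimality of $x$ nor the degree constraints, so it has a form that mentions no metric. An \emph{\st tour} of a graph is a connected spanning multigraph, made of copies of its edges, whose odd-degree vertices are $s$ and $t$.

\begin{cor}
Let $G$ be any simple graph with distinct vertices $s,t$, and let $x\ge0$ be a vector on its edges that satisfies the inequalities~\eqref{e:lp}. Then there is a probability distribution on the \st tours of $G$ in which every edge $e$ has expected multiplicity at most $\frac32x_e$.
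\end{cor}
\begin{proof}
Otherwise, by the separation theorem, there are nonnegative edge costs $c$ for which every \st tour costs more than $\frac32c(x)$. The graph is connected by~\eqref{e:lp}. Let $\bar c$ be its shortest-path metric, and extend $x$ by zeros. Theorem~\ref{t:main} gives a Hamiltonian \st path of $\bar c$-cost at most $\frac32\bar c(x)\le\frac32c(x)$. Replacing its edges by shortest paths yields an \st tour of $G$ with that cost, a contradiction.
\end{proof}

\section{Open questions}

The most immediate question is whether the bound $3/2$ extends to $T$-tours, in which an arbitrary even set $T$ replaces $\{s,t\}$. Traub~\cite{T} proved the bound $11/7$ there. The narrow cuts no longer form a chain, and we use the chain both in Lemma~\ref{l:cover} and in the coloring of the cells.

A second question is whether the best-of-many algorithm of~\cite{AKS}, or its version with deletion~\cite{SvZ}, already achieves $3/2$. Our trees are different from theirs, so our analysis does not decide this. Finally, we spend the full $\frac12c(x)$ on parity correction, as Wolsey does. The argument therefore gives nothing new for the circuit relaxation, whose integrality gap is conjectured to be $4/3$.

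\end{document}
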